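\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}

\title[Maximal hypersurfaces in nonsingular spacetimes]{Maximal hypersurfaces in nonsingular asymptotically flat spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a globally hyperbolic, asymptotically flat spacetime of dimension $n+1\geq 4$, which is timelike geodesically complete and satisfies the timelike convergence condition, contains exactly one maximal Cauchy hypersurface for each value of the time at spatial infinity. These hypersurfaces foliate an open region. No smallness, symmetry or uniformity in time is assumed. We also solve the Dirichlet problem for prescribed mean curvature on exterior domains in such spacetimes, and more generally under a causal condition which allows singularities.
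\end{abstract}
\maketitle

\section{Introduction and statement of the results}

Whether an isolated gravitating system admits a maximal slice, i.e., a spacelike Cauchy hypersurface with zero mean curvature, is one of the oldest existence questions in mathematical relativity. Lichnerowicz \cite{Li} used such slices to decouple the constraint equations, and they are the setting of the first proofs of the positive mass theorem \cite{SY79} and of the stability of the Minkowski spacetime \cite{CK} (cf.\ also \cite{MT}). In the flat case the theory is well developed. Entire maximal hypersurfaces are hyperplanes \cite{Ca,CY}, and the Dirichlet problem on bounded domains was solved in \cite{BS} (see \cite{BIMM} for unbounded mean curvature). Exterior domains were treated by Hong and Yuan \cite{HY} for maximal graphs, and by Bartolo, Caponio and Pomponio \cite{BCP} for prescribed mean curvature.

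In a curved spacetime, gradient estimates and regularity are available from the work of Gerhardt \cite{Ge} and Bartnik \cite{B84,B88}, once the hypersurfaces are known to stay in a compact region. The obstacle is the height estimate: as the boundary is moved to spatial infinity, the solutions of the Dirichlet problem may escape to the future or to the past. In fact there are asymptotically flat spacetimes with no maximal slice \cite{Br,Wi}. Existence is known near the Minkowski metric \cite{CB}, in stationary spacetimes \cite{BCO,CW}, and under the \emph{uniform interior condition} of Bartnik \cite{B84}. The last result asks for asymptotic flatness uniformly in time and, roughly speaking, for a bound, valid at all times, on the coordinate time that light needs to travel between the asymptotic region and any interior point. Without conditions of this kind one has slices which are maximal outside a compact set \cite{BCO}.

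Here we show that, if gravity is attractive, \emph{only a singularity can prevent the existence of maximal slices} (Theorem~\ref{main}). The proof has two parts. Theorem~\ref{ext} carries the exterior problem of \cite{BCP} over to curved spacetimes, under the sole global hypothesis that compact sets have relatively compact domains of dependence. Theorem~\ref{dod} shows that this hypothesis follows from timelike geodesic completeness. Our Cauchy hypersurfaces are always noncompact; for existence questions in spatially closed spacetimes we refer to \cite{G19,GL}.

Let $(M,g)$ be a smooth, connected, globally hyperbolic spacetime of dimension $n+1$, $n\geq3$, and signature $(-,+,\dots,+)$. By a \emph{Cauchy hypersurface} we always mean a smooth spacelike one. The second fundamental form of a spacelike hypersurface with future unit normal $\nu$ is $K(Y,Y')=g(D_Y\nu,Y')$, and its \emph{mean curvature} is $\tr K$. The \emph{timelike convergence condition}, or strong energy condition, is
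\begin{equation}\label{tcc}\tag{TCC}
\Ric(v,v)\geq0\quad\text{for all timelike }v\in TM.
\end{equation}
It holds in particular in vacuum. The \emph{domain of dependence} $D(A)$ of a subset $A$ of a Cauchy hypersurface is the set of points $p$ such that every inextendible causal curve through $p$ meets $A$.

We require asymptotic flatness only in an arbitrarily thin conical neighbourhood of spatial infinity, the type of region in which it is provided by the vacuum Einstein equations \cite{CO}.

\begin{ass}\label{af}
$S$ is a Cauchy hypersurface and $E\subset S$ is a domain with smooth, compact, possibly empty boundary. There exist $R_0,\vartheta>0$, $\delta\in(0,1)$ and an open set $\E\subset M$, with coordinates $(t,x)\in\R\times\R^n$ ranging over $\{r:=|x|>R_0,\ |t|<\vartheta r\}$ and $t$ increasing to the future, such that:
\begin{enumerate}
\item $S\cap\E=\{t=0\}\subset E$, and $r$, extended by $R_0$ to the rest of $S$, is continuous on $S$ and proper on $\overline E$;
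\item $|\partial^k(g-g_0)|\leq Cr^{-k-\delta}$ in $\E$ for $k=0,1,2$, where $g_0=-dt^2+|dx|^2$;
\item the mean curvature of $S$ is $O(r^{-2-\delta})$.
\end{enumerate}
\end{ass}

After shrinking $\E$, we fix a future timelike vector field $X$ on $M$ equal to $\partial_t$ in $\E$ (see Section~\ref{s2}). Its flow identifies $M$ with an open subset of $\R\times S$, consistently with the coordinates of $\E$, and every Cauchy hypersurface becomes a graph $t=u(y)$ over $S$. We write $\M(u)$ for the mean curvature of a spacelike graph. For $g=g_0$ it equals $\dv\big(\nabla u/\sqrt{1-|\nabla u|^2}\big)$.

Our main result is the following.

\begin{thm}\label{main}
Let $(M,g)$ be timelike geodesically complete and satisfy \eqref{tcc} and Assumption~\ref{af} with $E=S$. Then for every $T\in\R$ there exists a unique maximal Cauchy hypersurface $\Sigma_T=\{t=u_T\}$ such that $u_T\to T$ at infinity. Moreover,
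\begin{equation}\label{decay}
|u_T-T|+|\partial u_T|+r|\partial^2u_T|=O(r^{-\delta}),
\end{equation}
and the $\Sigma_T$ are the level sets of a $C^1$ function on an open subset of $M$, with timelike gradient and lapse $0<N\leq1$.
\end{thm}

Next let us consider the exterior Dirichlet problem
\begin{equation}\label{star}
\begin{cases}
\M(u)=H(u,\cdot)&\text{in }E,\\
u=0&\text{on }\partial E,\\
\displaystyle\lim_{r\to\infty}u=0.
\end{cases}
\end{equation}
The boundary datum is encoded in the choice of $S$. We assume that $H\in C^\infty(M)$ satisfies
\begin{equation}\label{h}\tag{H}
|H(p)|\leq C_H\,r(y)^{-2-\delta}\quad\text{whenever }y\in S\text{ and }p\in J^+(y)\cup J^-(y).
\end{equation}
Every compactly supported $H$ is admissible. By a \emph{solution} of \eqref{star} we mean a function $u\in C^\infty(E)\cap C^0(\overline E)$ satisfying it, whose graph is achronal and is spacelike over $E$.

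\begin{thm}\label{ext}
Let \eqref{tcc}, Assumption~\ref{af} and \eqref{h} hold. If $D(A)$ is relatively compact in $M$ for every compact $A\subset\overline E$, then \eqref{star} has a solution, with $u=O(r^{-\delta})$.
\end{thm}

The last theorem involves no asymptotic condition.

\begin{thm}\label{dod}
Let $(M,g)$ be timelike geodesically complete and satisfy \eqref{tcc}, and let $S$ be a noncompact Cauchy hypersurface. Then $D(A)$ is relatively compact for every compact $A\subset S$.
\end{thm}

\begin{rmk}
Some comments on these statements are in order.
\begin{itemize}
\item[(1)] Condition (3) in Assumption~\ref{af} is a normalization of $t$. If (2) holds for $k\leq4$, then (3) can be arranged by modifying $S$ near infinity (Lemma~\ref{gauge}). In that case maximal Cauchy hypersurfaces exist for any rate of decay $\delta>0$, whatever the mean curvature of $S$.
\item[(2)] Completeness cannot be dropped from Theorem~\ref{main}, even in vacuum, by the examples in \cite{Br,Wi}.
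\item[(3)] Theorem~\ref{ext} allows singularities in the future and in the past of $S\setminus\overline E$. For instance, its causal hypothesis holds outside the bifurcation sphere of the Kruskal spacetime. For $H=0$ it is thus a non-stationary counterpart of the existence of maximal slices bounded by a bifurcation surface \cite{CW}.
\item[(4)] The points of $\E$ are not required to cover an infinite time interval at any fixed $x$, and no bound on the metric is assumed outside $\E$. On the other hand, \cite{B84} needs no energy condition, and in flat space \cite{BCP} admits rougher data than we do and no decay of $H$ in time.
\item[(5)] We do not claim that the hypersurfaces $\Sigma_T$ cover all of $M$.
\end{itemize}
\end{rmk}

Combining the last two theorems with \cite{B88}, we see that in nonsingular spacetimes the Dirichlet problem can be solved without assuming any barrier.

\begin{cor}\label{cor}
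Under the assumptions of Theorem~\ref{dod}, for every relatively compact smooth domain $O\subset S$ and every $H\in C^\infty(M)$ there exists a smooth spacelike hypersurface spanning $\partial O$ with mean curvature $H$. If Assumption~\ref{af} and \eqref{h} hold, then \eqref{star} has a solution as well.
\end{cor}

We close this introduction by describing the method. Instead of the coordinate height of a hypersurface $\Sigma$, we estimate its Lorentzian distance $d$ from $S$, by maximizing $w(y)+d(y,p)$ over $y\in S$ and $p\in\Sigma$ for a suitable weight $w$. For $w=0$ this is the argument of Brill and Flaherty \cite{BF}. For general $w$, the second variation produces the operator of Jang's equation \cite{Ja,SY81,AEM}, applied to $w$. Barriers for this operator live on $S$, so they can be used even if $\Sigma$ leaves the region where the metric is controlled. Unlike spacelike graphs, they can also be arbitrarily steep. With them we show that a failure of the height estimate produces an observer who never sees beyond a compact part of $S$. We then show, using completeness in both time directions, that no such observer exists.

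\section{Geometric setting}\label{s2}

Throughout the paper \eqref{tcc} is in force and $S$ is a Cauchy hypersurface, hence connected and acausal. We denote by $h$ and $\nabla$ its metric and connection. We use the following standard consequences of global hyperbolicity (see \cite{BEE,HE}).

The Lorentzian distance $d$ is finite and continuous, it satisfies the reverse triangle inequality, and causally related points are joined by a maximizing causal geodesic. The causal relation is closed. For compact $A$, the sets $J^\pm(A)$ are closed and the sets $J^\pm(A)\cap S$ are compact. A future or past inextendible causal curve eventually leaves every compact set. Consider a sequence of future directed causal curves issuing from a compact set, which are inextendible or have diverging endpoints. Parametrized by arc length in a complete Riemannian metric, they subconverge locally uniformly to a future inextendible causal \emph{limit curve} $\eta$. Any point of $I^-(\eta)$ lies in the chronological past of all but finitely many curves of the subsequence.

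We also note that
\begin{equation}\label{clos}
J^-(p)\cap S=\overline{I^-(p)\cap S}\qquad\text{for }p\in I^+(S).
\end{equation}
Indeed, given $y\in J^-(p)\cap S$, take points $p_k\to y$, $p_k\neq y$, on a causal curve from $y$ to $p$, and project them to $S$ along a timelike vector field. All statements have time duals, in which $K$ changes sign.

For a smooth function $w$ on an open subset of $S$ let us set
\[
W:=\sqrt{1+|\nabla w|^2},\qquad V_w:=W\nu-\nabla w,
\]
\[
\J(w):=\Big(h^{ij}-\frac{\nabla^iw\nabla^jw}{W^2}\Big)\big(WK_{ij}-\nabla_i\nabla_jw\big).
\]
Thus $V_w$ is a future unit timelike field along $S$, and $\J(w)=0$ is Jang's equation.

\begin{lem}\label{focus}
Let $w$ be smooth on an open set $O\subset S$, let $p\in I^+(S)$, and let $y$ be a local maximum point of $w+d(\cdot,p)$ on $O\cap J^-(p)$.
\begin{enumerate}
\item We have $L:=d(y,p)>0$, $p=\exp_y(LV_w(y))$ and $\J(w)(y)\geq-n/L$.
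\item If $p$ lies on a smooth spacelike hypersurface $\Sigma$, with mean curvature $H_\Sigma$, and $(y,p)$ is a local maximum point of $w(y')+d(y',p')$ on $O\times\Sigma$, then $\J(w)(y)\geq H_\Sigma(p)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c$ be a maximizing geodesic from $y$ to $p$. Take a point $p_0=\exp_y\xi\neq y$ on $c$ in a convex normal neighbourhood of $y$, and put
\begin{equation}\label{Q}
Q_{p_0}(y'):=-g(\exp_{y'}^{-1}p_0,\exp_{y'}^{-1}p_0).
\end{equation}
This is a smooth function, whose differential at $y$ is $2g(\xi,\cdot)$. If $y'$ is near $y$ and $Q_{p_0}(y')\geq0$, then $y'\in J^-(p)$ and $d(y',p)\geq\sqrt{Q_{p_0}(y')}+d(p_0,p)$, with equality at $y$. Hence $w+\sqrt{Q_{p_0}}$ has a local maximum at $y$ on $S\cap\{Q_{p_0}\geq0\}$. This is impossible if $\xi$ is lightlike, because then $Q_{p_0}|_S$ vanishes at $y$ with nonzero gradient. So $L>0$ and, parametrizing $c$ by arc length, we get $dw=-g(c'(0),\cdot)$ on $T_yS$, i.e., $c'(0)=V_w(y)$.

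The map $(\sigma,y')\mapsto\exp_{y'}(\sigma V_w(y'))$ gives coordinates on $M$ near $y$. Set $V:=\partial_\sigma$ and $\tau:=w(y')+\sigma$. As in the Gauss lemma, $g(V,\partial_{y^i})$ does not depend on $\sigma$, so it equals $-\partial_iw$. Hence $V=-\grad\tau$, and the level sets of $\tau$ are spacelike with mean curvature $\dv_MV$. For $Y,Y'\in TS$ we have
\[
g(D_YV,Y')=WK(Y,Y')-\nabla^2w(Y,Y').
\]
The symmetric form $DV$ annihilates $V$, and the orthogonal projection of $TS$ onto $V^\perp$ pulls $g$ back to $h+dw\otimes dw$. Taking the trace, we obtain $\dv_MV=\J(w)$ on $S$.

For small $\eps>0$ let $\Gamma$ be the level set of $\tau$ through $c(\eps)$. A point of $\Gamma$ near $c(\eps)$ has coordinates $(\sigma,y')$ with $\sigma=\eps+w(y)-w(y')>0$. Suppose that a timelike curve of length $\ell$ joins it to $p$ or, in case (2), to a point of $\Sigma$ near $p$. Then $w(y')+\sigma+\ell\leq w(y)+L$, i.e., $\ell\leq L-\eps$. Thus $c|_{[\eps,L]}$ locally maximizes length among such curves; in case (2) it is orthogonal to $\Sigma$. Let $e_1,\dots,e_n$ be a parallel orthonormal frame normal to $c$. Summing the second variations of length along the fields $fe_i$, we get
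\[
\int_\eps^L\big(f^2\Ric(c',c')-nf'^2\big)\,d\sigma+f(L)^2H_\Sigma(p)-f(\eps)^2\dv_MV(c(\eps))\leq0,
\]
where in case (1) we require $f(L)=0$ and omit the middle term. Take $f=L-\sigma$ in case (1) and $f=1$ in case (2), use \eqref{tcc}, and let $\eps\to0$.
\end{proof}

Our weights will have the form $w=f(s)$, where $s$ is a smooth function with $a:=|\nabla s|>0$. Let $e:=\nabla s/a$ and
\[
\theta_s:=\tr_{e^\perp}K+\dv e.
\]
This is the expansion of the level sets of $s$ along the future null normal $\nu+e$. Since $\tr_{e^\perp}\nabla^2s=a\dv e$, we have
\begin{equation}\label{exact}
\J(w)=W\tr_{e^\perp}K-f'a\dv e+\frac{K(e,e)}{W}-\frac{f'\,\nabla^2s(e,e)+f''a^2}{W^2}.
\end{equation}
Using $0\leq W-|f'|a\leq1/W$, we deduce that
\begin{equation}\label{steep}
\J(w)\leq|f'|a\,\theta_s-\frac{f''a^2}{W^2}+\frac CW\qquad\text{if }f'<0,
\end{equation}
where $C$ is uniform on compact sets and does not depend on $f$.

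The next lemma is the infinitesimal form of the area theorem for horizons. It is usually derived from null completeness (cf.\ \cite{CDGH,G00}), which we do not assume.

\begin{lem}\label{visc}
Let $M$ be timelike geodesically complete. Let $s$ be smooth near $q\in S$, with $s(q)=0$ and $\nabla s(q)\neq0$, and let $\eta$ be a causal curve issuing from $q$.
\begin{enumerate}
\item If $\eta$ is future directed and inextendible, and $s\geq0$ on $I^-(\eta)\cap S$ near $q$, then $\theta_s(q)\geq0$.
\item If $\eta$ is past directed and inextendible, and $s\leq0$ on $I^+(\eta)\cap S$ near $q$, then $\theta_s(q)\leq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (2) is the time dual of (1) applied to $-s$. To prove (1), assume that $\theta_s(q)<0$. Take coordinates on $S$ centred at $q$ and replace $s$ by $s+|y|^4$. On a small closed ball $\overline B$ around $q$ we have $\nabla s\neq0$ and $\theta_s<0$, while $s\geq|y|^4$ on
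\[
G:=\overline B\cap\overline{I^-(\eta)\cap S}.
\]
For small $\eps>0$, the set $G\cap\{s\leq\eps\}$ does not meet $\partial B$. Let $w:=\log(\eps-s)$ on $O:=B\cap\{s<\eps\}$. Here $f''=-f'^2$, and $|f'|\geq1/\eps$ on $G\cap O$. By \eqref{steep} we can therefore fix $\eps$ so that $\J(w)\leq-1$ on $G\cap O$.

Let $p\neq q$ be a point of $\eta$. By \eqref{clos}, $q\in J^-(p)\cap\overline B\subset G$. Hence $w+d(\cdot,p)$ attains its maximum on $O\cap J^-(p)$ at some $y\in G$. By Lemma~\ref{focus}, $p=\exp_y(LV_w(y))$ with $L=d(y,p)\leq n$. Consequently $w(y)\geq w(q)-n$, so $y$ lies in a compact set $G'\subset O$ independent of $p$. Thus $\eta$ is contained in
\[
\{\exp_y(LV_w(y)):y\in G',\ 0\leq L\leq n\}.
\]
This set is compact by completeness, contradicting the inextendibility of $\eta$.
\end{proof}

\begin{dfn}
An open set $U\subset S$ is a \emph{future shadow} if from every point of $\overline U$ there issues a future inextendible causal curve $\eta$ with $I^-(\eta)\cap S\subset U$. \emph{Past shadows} are defined time dually.
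\end{dfn}

The following is a version of Galloway's maximum principle for null hypersurfaces \cite{G00} (see also \cite{AGH}). Since Lemma~\ref{visc} only gives inequalities in the viscosity sense, we include a proof.

\begin{lem}\label{contact}
Let $M$ be timelike geodesically complete. Let $U$ be a future shadow and $P$ a past shadow, with $U\cap P=\emptyset$. Then, near each of its points, $Z:=\overline U\cap\overline P$ is a smooth hypersurface of $S$ having $U$ on one side and $P$ on the other. Its expansion along $\nu+e$ vanishes, where $e$ is the unit normal pointing into $U$.
\end{lem}

\begin{proof}
Let $q\in Z$, and take coordinates $(z,\zeta)\in\R^{n-1}\times\R$ on $S$ centred at $q$. Fix a neighbourhood $\mathcal N$ of $q$ in $M$, relatively compact in a convex normal one. For $y\in\partial U$ near $q$, let $p_0$ be the first point at which the curve $\eta$ issuing from $y$ meets $\partial\mathcal N$. The vector $\exp_y^{-1}p_0$ is lightlike, since $y\notin U$, and it ranges in a compact set of nonzero vectors. So the function $Q_{p_0}|_S$ in \eqref{Q} vanishes at $y$, its gradient at $y$ is uniformly bounded away from zero, and its Hessian is uniformly bounded. The points near $y$ where it is positive lie in $I^-(p_0)\cap S\subset U$. Hence there exists $\rho>0$ such that each $y\in\partial U$ near $q$ lies on the boundary of an open coordinate ball of radius $\rho$ contained in $U$. The same holds for $P$.

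The two balls at $q$ are disjoint, so after a rotation their centres are $(0,\rho)$ for $U$ and $(0,-\rho)$ for $P$. The ball at $y\in\partial U$ is disjoint from the second of these, so its centre tends to $(0,\rho)$ as $y\to q$. Consider a small cylinder $\{|z|<\rho_1,\ |\zeta|<\rho_1\}$. Its top lies in $U$, its bottom lies in $P$, and the vertical segment above any point of $\partial U$ lies in $U$. Thus in the cylinder $U=\{\zeta>\phi_1(z)\}$, where $\phi_1$ is the minimum of a family of functions bounded in $C^2$, whose graphs are pieces of the spheres above. So $\phi_1$ is Lipschitz and semiconcave. Likewise $P=\{\zeta<\phi_2(z)\}$, with $\phi_2$ Lipschitz and semiconvex. The function $v:=\phi_1-\phi_2$ is nonnegative and $v(0)=0$.

For smooth $\phi$, the value of $\theta_{\zeta-\phi}$ on the graph of $\phi$ has the form
\[
\Theta(\phi)=-A^{ij}(z,\phi,\partial\phi)\partial_{ij}\phi+B(z,\phi,\partial\phi),
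\]
with smooth coefficients and $A$ positive definite. By Lemma~\ref{visc}, $\Theta(\phi_1)\geq0\geq\Theta(\phi_2)$ wherever both functions have a second order expansion, hence almost everywhere. If at such a point $\partial^2v\geq-I$, then $\partial^2\phi_2=\partial^2\phi_1-\partial^2v$ is bounded from both sides by a uniform constant. Subtracting the two inequalities, we get at these points
\begin{equation}\label{lin}
A_1^{ij}\partial_{ij}v\leq C_1(v+|\partial v|),\qquad A_1:=A(z,\phi_1,\partial\phi_1).
\end{equation}

Assume that $v\not\equiv0$. Then there is a closed ball $\overline B(z_0,\varrho)$ in $\{|z|<\rho_1\}$ on which $v$ vanishes at exactly one point $z_1$, lying on its boundary. Let $\psi:=e^{-\alpha|z-z_0|^2}-e^{-\alpha\varrho^2}$, and let $B'$ be a small ball centred at $z_1$. For large $\alpha$,
\begin{equation}\label{hopf}
A_1^{ij}\partial_{ij}\psi-C_1(\psi+|\partial\psi|)\geq c>0\quad\text{in }B'.
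\end{equation}
For small $\eps>0$ we have $\eps\,\partial^2\psi\geq-I/2$ in $B'$ and $v-\eps\psi>0$ on $\partial B'$. So $v-\eps\psi$ has a nonpositive minimum at some $\hat z\in B'$. Apply the theorem of Alexandrov and the lemma of Jensen \cite[Theorem A.2 and Lemma A.3]{CIL} to $v-\eps\psi+|z-\hat z|^4$. They give points $z_k\to\hat z$, at which $\phi_1$ and $\phi_2$ have second order expansions, such that
\[
v\leq\eps\psi+o(1),\qquad\partial v=\eps\,\partial\psi+o(1),\qquad\partial^2v\geq\eps\,\partial^2\psi-o(1).
\]
This contradicts \eqref{lin} and \eqref{hopf}. Hence $\phi_1=\phi_2$. This function is of class $C^{1,1}$ and solves $\Theta=0$ almost everywhere, so it is smooth by \cite[Theorem 9.19]{GT}.
\end{proof}

Next let $Z_0\subset S$ be a compact, connected, two-sided hypersurface without boundary, and let $\zeta$ be a signed distance from it. For small functions $\phi$ on $Z_0$ we define $\Theta(\phi)$ as above. The foliation in the next lemma is the one used in \cite{G08}.

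\begin{lem}\label{dich}
If $\Theta(0)=0$, then at least one of the following holds:
\begin{itemize}
\item[(a)] there exist smooth functions $\phi_j>0$ on $Z_0$, converging uniformly to $0$, with $\Theta(\phi_j)>0$;
\item[(b)] $Z_0$ is the zero set of a smooth function $s$, defined near it, with $\nabla s\neq0$ and the same sign as $\zeta$, such that $\theta_s\leq0$ on $\{0\leq s\leq s_0\}$ for all small $s_0>0$.
\end{itemize}
\end{lem}

\begin{proof}
The linearization $\mathcal L$ of $\Theta$ at $0$ is $-\Delta$ plus terms of lower order. It has a real simple eigenvalue $\lambda$ with a positive eigenfunction $\varphi$, and its adjoint has a positive eigenfunction with the same eigenvalue \cite[Lemma 4.1]{AMS}. Since $\Theta(\sigma\varphi)=\sigma\lambda\varphi+O(\sigma^2)$, we get (a) if $\lambda>0$, and (b), with $s=\zeta/\varphi$, if $\lambda<0$.

If $\lambda=0$, the kernel of $\mathcal L$ is $\R\varphi$ and its range contains no nonzero constant. So the map
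\[
(\phi,\kappa)\mapsto\Big(\Theta(\phi)-\kappa,\int_{Z_0}\phi\Big),
\]
from $C^{2,\alpha}\times\R$ to $C^{0,\alpha}\times\R$, has invertible differential at the origin. The preimages of $(0,\sigma)$ form a smooth family with $\Theta(\phi_\sigma)=\kappa(\sigma)$, and $\partial_\sigma\phi_\sigma|_{\sigma=0}$ is a positive multiple of $\varphi$. The graphs of the $\phi_\sigma$ are then the level sets $\{s=\sigma\}$ of a smooth function. If $\kappa(\sigma_j)>0$ for a sequence $\sigma_j\downarrow0$, we get (a). Otherwise we get (b).
\end{proof}

We also need the topological part of Penrose's argument \cite{Pe}.

\begin{lem}\label{pen}
If $S$ is noncompact and $B\subset S$ is compact and nonempty, there is a past inextendible causal curve $\eta$ issuing from $B$ such that $I^+(\eta)\cap B=\emptyset$.
\end{lem}

\begin{proof}
The set $\partial I^-(B)=J^-(B)\setminus I^-(B)$ is a closed achronal topological hypersurface containing $B$. Its projection to $S$ along a timelike vector field is open, hence cannot be compact. So it contains a diverging sequence $(p_j)_j$. Past directed causal curves from $B$ to $p_j$ do not meet $I^-(B)$, and neither does a limit curve.
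\end{proof}

Let us now turn to the asymptotic region, assuming (1) and (2) of Assumption~\ref{af}. For large $R$, the set $\{r\geq R,\ |t|\leq\vartheta r/2\}$ is closed in $M$. Indeed, its points with $r\to\infty$ are causally related to diverging points of $S$, so they diverge. Thus $\partial_t$ extends from this set to a future timelike field $X$ on $M$. Renaming $R_0$ and $\vartheta$, we can assume that in $\E$
\begin{equation}\label{cone}
X=\partial_t,\qquad g(X,X)\leq-\tfrac14,\qquad|\dot x|\leq2|\dot t|\ \text{ along causal curves}.
\end{equation}
In $\E$ the mean curvature operator has the form
\begin{equation}\label{mc}
\M(u)=a^{ij}(g,\partial u)\,\partial_{ij}u+b(g,\partial u)\cdot\partial g.
\end{equation}
Here $g$ and $\partial g$ are evaluated at $(u(x),x)$, the coefficients are smooth and elliptic on spacelike graphs, and $a^{ij}(g_0,0)=\delta^{ij}$.

\begin{lem}\label{cauchy}
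Let $u$ be a continuous function on $S$, with graph in $M$, such that $u=0$ outside $E$ and $u=o(r)$. Then no future or past inextendible causal curve stays in the closed region over $\overline E$ between $S$ and the graph of $u$. If the graph is smooth and spacelike, it is a Cauchy hypersurface.
\end{lem}

\begin{proof}
The part of the region where $r$ is bounded is compact. So such a curve would eventually stay in $\E$, with $r\to\infty$ and $|t|=o(r)$, whereas $r\leq2|t|+C$ by \eqref{cone}. An inextendible causal curve crosses $S$, and by the first statement it must also meet the graph. If the graph is spacelike, the curve can cross it only from below to above, hence only once.
\end{proof}

Part (2) of the next lemma is essentially contained in \cite{BCO}.

\begin{lem}\label{gauge}
\mbox{}
\begin{enumerate}
\item Under Assumption~\ref{af}, for every $T\in\R$ there is a Cauchy hypersurface which is given by $t=T$ for large $r$ and satisfies Assumption~\ref{af} in the coordinates $(t-T,x)$.
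\item If conditions (1) and (2) of Assumption~\ref{af} hold, the latter for $k\leq4$, then some Cauchy hypersurface satisfies all of Assumption~\ref{af} with $\delta/2$ in place of $\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi_R=\chi(r/R)$ be a smooth cut-off, equal to $0$ for $r\leq R$ and to $1$ for $r\geq2R$.

(1) For large $R$ the graph of $T\chi_R$ is spacelike, so it is a Cauchy hypersurface by Lemma~\ref{cauchy}. By \eqref{mc}, $\M(T)-\M(0)=O(r^{-2-\delta})$.

(2) Let $\beta:=1-\delta/2\in(0,1)$, and let $C^{k,\alpha}_\beta$ be the usual weighted H\"older space of functions on $\R^n$ growing at most like $r^\beta$. The operator $\Delta\colon C^{3,\alpha}_\beta\to C^{1,\alpha}_{\beta-2}$ has the bounded right inverse
\[
Gf(x)=\int_{\R^n}\big(\Phi(x-z)-\Phi(z)\big)f(z)\,dz,
\]
where $\Phi$ is the fundamental solution. By \eqref{mc}, the map $u\mapsto\chi_R(\Delta u-\M(u))$, from the unit ball of $C^{3,\alpha}_\beta$ to $C^{1,\alpha}_{\beta-2}$, has supremum norm and Lipschitz constant $O(R^{-\delta/2})$. For large $R$ its composition with $G$ is a contraction of that ball. The fixed point $u_*$ is smooth, and $\M(u_*)=0$ for $r\geq2R$. The graph of $\chi_Ru_*$ is a Cauchy hypersurface by Lemma~\ref{cauchy}, and it has the required properties in the coordinates $(t-u_*(x),x)$.
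\end{proof}

Finally, we state the results of Bartnik \cite{B88} that we use. Graphs are taken along any fixed timelike vector field.

\begin{thm}[Bartnik]\label{bart}
Let $H\in C^\infty(M)$.
\begin{enumerate}
\item Let $O\subset S$ be a relatively compact open set with smooth nonempty boundary, and let $D(\overline O)$ be relatively compact. Then there exists $u\in C^\infty(O)\cap C^0(\overline O)$, vanishing on $\partial O$, whose graph is achronal, is contained in $D(\overline O)$, and is spacelike with mean curvature $H$ over $O$.
\item Let $u_j$ have smooth, spacelike, achronal graphs with mean curvature $H$, converging locally uniformly to the graph of $u$ over an open set $O\subset S$. Suppose that the graph of $u$ contains no null geodesic without endpoints over $O$. Then $u$ is smooth, its graph is spacelike with mean curvature $H$, and $u_j\to u$ in $C^\infty_{\rm loc}(O)$.
\item There exist $\eps_0,C>0$, depending only on $n$, with the following property. Let $g$ be a smooth metric on $(-1,1)\times B(0,1)$ with $\|g-g_0\|_{C^2}\leq\eps_0$, and let $u\colon B(0,1)\to(-\eps_0,\eps_0)$ have a smooth spacelike maximal graph. Then $|g(\nu,\partial_t)|\leq C$ over $B(0,1/2)$.
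\end{enumerate}
\end{thm}

Statement (1) is \cite[Theorem 4.1]{B88}; the singular set appearing there is empty because $\partial O$ is acausal. Statement (2) is the convergence theorem of \cite[Section 3]{B88}. Statement (3) is the interior gradient estimate of the same section, applied with the time function $t+(1-2|x|^2)/10$.

\section{Proofs of the main results}\label{s3}

We begin with the compactness of domains of dependence. The geodesic $\gamma$ below is an $S$-ray in the sense of \cite{EG}.

\begin{proof}[Proof of Theorem~\ref{dod}]
Assume the contrary. Up to reversing time, there is a diverging sequence $(p_j)_j$ in $D(A)\cap I^+(S)$. Let $y_j\in A$ maximize $d(\cdot,p_j)$ on $S$. By Lemma~\ref{focus} with $w=0$, we have $p_j=\exp_{y_j}(L_j\nu)$, where $L_j=d(y_j,p_j)$. By completeness $L_j\to\infty$. Up to a subsequence $y_j\to y_0$, and the normal geodesics from $y_j$ converge to $\gamma(\sigma):=\exp_{y_0}(\sigma\nu)$, $\sigma\geq0$. The reverse triangle inequality gives, in the limit,
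\begin{equation}\label{ray}
d(y,\gamma(\sigma))\leq\sigma\qquad\text{for all }y\in S,\ \sigma\geq0.
\end{equation}
Let $U:=I^-(\gamma)\cap S$. Every point of $U$ lies in $I^-(p_j)$ for large $j$, so $U\subset A$. From any point of $U$ we can reach $\gamma$ along a timelike curve and then follow $\gamma$. Taking limit curves, we see that $U$ is a future shadow.

Let $\mathcal C$ be the family of past inextendible causal curves $\eta$ issuing from $S$ such that $I^+(\eta)\cap U=\emptyset$. It is closed under taking limit curves. Set
\[
P:=\bigcup_{\eta\in\mathcal C}I^+(\eta)\cap S.
\]
By concatenation every point of $P$, and hence of $\overline P$, is the initial point of a curve in $\mathcal C$. Thus $P$ is a past shadow disjoint from $U$. Conversely, by \eqref{clos} the initial point of any curve in $\mathcal C$ lies in $\overline P$. Lemma~\ref{pen}, applied to $\overline U$, shows that the compact set $Z:=\overline U\cap\overline P$ is nonempty.

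By Lemma~\ref{contact}, $Z$ is a smooth hypersurface without boundary, with finitely many components. It has a tubular neighbourhood in which $U=\{\zeta>0\}$, where $\zeta$ is the signed distance, and $\Theta(0)=0$. We apply Lemma~\ref{dich} to each component and distinguish two cases.

Suppose first that (a) holds on every component. We obtain positive functions $\phi_j\to0$ on $Z$ with $\Theta(\phi_j)>0$. The sets
\[
B_j:=\overline U\setminus\{0\leq\zeta<\phi_j\}
\]
are compact and nonempty. By Lemma~\ref{pen} there are past inextendible causal curves $\eta_j$, issuing from points $q_j\in B_j$, with $I^+(\eta_j)\cap B_j=\emptyset$. Each point of $U$ belongs to $B_j$ for large $j$, so any limit curve of $(\eta_j)_j$ belongs to $\mathcal C$. Hence, up to a subsequence, $q_j$ converges to a point of $Z$. For large $j$, the point $q_j$ is then in the tubular neighbourhood, where $B_j=\{\zeta\geq\phi_j\}$. Near $q_j$ the function $\zeta-\phi_j$ is negative on $I^+(\eta_j)\cap S$. Since $q_j\in B_j$ lies in the closure of this set, the function vanishes at $q_j$. Lemma~\ref{visc}--(2) gives $\Theta(\phi_j)\leq0$ at $q_j$, a contradiction.

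Suppose now that (b) holds on some component $Z_0$. Choose $s_0$ so that the compact collar $G:=\{0\leq s\leq s_0\}$ is contained in $U\cup Z_0$. Fix $y_1\in G$ with $s(y_1)=s_0/2$, and $\sigma_1$ such that $y_1\in I^-(\gamma(\sigma_1))$. Let $w=f(s):=\Lambda e^{-\mu s}$. We first choose $\mu$ so that $\mu a>2C$ on $G$, with $C$ as in \eqref{steep}. Then we choose $\Lambda$ so large that
\[
|f'|a\geq1\ \text{ on }G,\qquad f(s_0/2)-f(s_0)>\sigma_1.
\]
Since $\theta_s\leq0$, $f''=\mu|f'|$ and $|f'|a\geq W/2$, inequality \eqref{steep} yields
\begin{equation}\label{neg}
\max_G\J(w)\leq\max_G\frac{C-\mu a/2}{W}<0.
\end{equation}
For $\sigma>\sigma_1$ let $y_\sigma$ maximize $w+d(\cdot,\gamma(\sigma))$ on $G\cap J^-(\gamma(\sigma))$. Comparing with $y_1$, we get
\[
w(y_\sigma)+d(y_\sigma,\gamma(\sigma))\geq f(s_0/2)+\sigma-\sigma_1>f(s_0)+\sigma.
\]
By \eqref{ray}, $s(y_\sigma)\neq s_0$. Also $s(y_\sigma)\neq0$, because $J^-(\gamma(\sigma))\cap S\subset U$. Hence Lemma~\ref{focus} applies and gives $\J(w)(y_\sigma)\geq-n/d(y_\sigma,\gamma(\sigma))$. As $w$ is bounded, this distance tends to infinity with $\sigma$, contradicting \eqref{neg}.
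\end{proof}

We now work under the assumptions of Theorem~\ref{ext}. For large $j$ let $O_j:=E\cap\{r<j\}$. Let $u_j$ be given on $\overline O_j$ by Theorem~\ref{bart}--(1), and let $\Sigma_j\subset D(\overline O_j)$ be its compact graph. The height estimate is the following.

\begin{prop}\label{height}
There exist $R_1,\Lambda>0$, independent of $j$, such that
\[
\max\{d(y,p),d(p,y)\}\leq\Lambda\,r(y)^{-\delta}
\]
for all $p\in\Sigma_j$ and all $y\in S$ with $r(y)\geq R_1$.
\end{prop}

\begin{proof}
By time duality it is enough to estimate $d(y,p)$. Let us apply \eqref{exact} with $s=r$ and $w=f(r):=-\Lambda r^{-\delta}$, so that $f'>0$ and $f''=-(1+\delta)f'/r$. By Assumption~\ref{af},
\[
a=1+O(r^{-\delta}),\qquad\Big|a\dv e-\frac{n-1}{r}\Big|+|\nabla^2r(e,e)|+|K|=O(r^{-1-\delta}).
\]
Both $|W-1|$ and $|W^{-1}-1|$ are at most $f'a$. So the two terms of \eqref{exact} containing $K$ add up to $\tr K+O(f'r^{-1-\delta})$. Therefore
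\[
\J(w)\leq\tr K-\frac{f'}{r}\big(n-2-\delta-Cr^{-\delta}\big),
\]
with $C$ independent of $\Lambda$. Recall that $n-2-\delta>0$ and $\tr K=O(r^{-2-\delta})$. Hence there exist $R_1>R_0$ and $\Lambda_0>0$ such that
\begin{equation}\label{barrier}
\J(-\Lambda r^{-\delta})<-C_H\,r^{-2-\delta}\quad\text{on }\{r\geq R_1\},\text{ for all }\Lambda\geq\Lambda_0.
\end{equation}
It is essential that $R_1$ does not depend on $\Lambda$.

Let us set
\[
\ell_j:=\max\{d(y,p):y\in S,\ p\in\Sigma_j\},\qquad\Lambda_j:=\max\{\Lambda_0,\ell_jR_1^\delta\}.
\]
We claim that
\begin{equation}\label{first}
d(y,p)\leq\Lambda_j\,r(y)^{-\delta}\qquad\text{for }p\in\Sigma_j,\ r(y)\geq R_1.
\end{equation}
Otherwise $d(y,p)-\Lambda_jr(y)^{-\delta}$ has a positive maximum at some pair $(y,p)$. There $r(y)>R_1$, by the choice of $\Lambda_j$. Moreover $p\in I^+(S)$, so $p$ is an interior point of $\Sigma_j$. By Lemma~\ref{focus}--(2) and \eqref{h},
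\[
\J(-\Lambda_jr^{-\delta})(y)\geq H(p)\geq-C_H\,r(y)^{-2-\delta},
\]
against \eqref{barrier}. This proves \eqref{first}.

It remains to show that $(\ell_j)_j$ is bounded. Assume that $\ell_j\to\infty$ along a subsequence, and let $A:=\overline E\cap\{r\leq2R_1\}$. By \eqref{first} and the inclusion $\Sigma_j\subset D(\overline E)$, for large $j$ we have
\begin{equation}\label{gap}
d(y,p)\leq2^{-\delta}\ell_j\qquad\text{for }p\in\Sigma_j,\ y\in S\setminus A.
\end{equation}
Let $(y_j,p_j)$ realize $\ell_j$. Then $y_j\in A$, and $p_j=\gamma_j(\ell_j)$, where $\gamma_j$ is the unit normal geodesic from $y_j$. Up to a subsequence $y_j\to y_0$. Let $\gamma\colon[0,\sigma_*)\to M$, $\sigma_*\leq\infty$, be the future inextendible unit normal geodesic from $y_0$.

Fix $\sigma\in(0,\sigma_*)$ and $y\in I^-(\gamma(\sigma))\cap S$. For large $j$ we have $y\in I^-(\gamma_j(\sigma))$, and so $d(y,p_j)\geq\ell_j-\sigma$. By \eqref{gap}, $y\in A$. In view of \eqref{clos}, the whole of $\gamma$ lies in $D(A)$. This is impossible, since $D(A)$ is relatively compact.
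\end{proof}

As in \cite{BCP}, light rays in the limit graph will be excluded by the decay at infinity and by the acausality of the boundary.

\begin{proof}[Proof of Theorem~\ref{ext}]
By \eqref{cone}, the length of a vertical segment in $\E$ is at least half the variation of $t$ along it. Hence Proposition~\ref{height} gives $\min\{|u_j|,\vartheta r\}\leq2\Lambda r^{-\delta}$ for $R_1\leq r\leq j$. So there exists $R_2\geq R_1$, with $2\Lambda R_2^{-\delta}<\vartheta R_2$, such that
\begin{equation}\label{outer}
|u_j|\leq2\Lambda r^{-\delta}\qquad\text{for }R_2\leq r\leq j.
\end{equation}

Let us show that the rest of $\Sigma_j$ stays in a fixed compact set. Consider the compact sets
\[
G:=\{r=R_2,\ |t|\leq2\Lambda R_2^{-\delta}\},\qquad A:=\overline E\cap\big(\{r\leq R_2\}\cup J^+(G)\cup J^-(G)\big).
\]
Let $p\in\Sigma_j$ lie over $\{r\leq R_2\}$, and let $c$ be a causal curve from $p$ to a point $y\in S$. Then $y\in\overline E$. If $r(y)>R_2$, the curve $c$ contains a point lying over $\{r=R_2\}$. Since $\Sigma_j$ is achronal, this point is between $S$ and $\Sigma_j$, hence in $G$. In either case $y\in A$. Thus $p$ belongs to $D(A)$, which is relatively compact.

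Achronal graphs contained in a compact set are equi-Lipschitz. So a subsequence of $(u_j)_j$ converges locally uniformly on $\overline E$ to a function $u$ with achronal graph. We have $u=0$ on $\partial E$, and $u=O(r^{-\delta})$ by \eqref{outer}.

Suppose that the graph of $u$ contains a null geodesic without endpoints over $E$. By Lemma~\ref{cauchy} it is not inextendible in either direction, so it has two endpoints on $\partial E$. This contradicts the acausality of $S$. By Theorem~\ref{bart}--(2), $u$ is a solution of \eqref{star}.
\end{proof}

Two more lemmas are needed for Theorem~\ref{main}. In both we suppose that Assumption~\ref{af} holds with $E=S$.

\begin{lem}\label{deriv}
Let $u$ be a bounded function on $S$ with smooth spacelike maximal graph. Then $|\partial u|+r|\partial^2u|\leq Cr^{-\delta}$ for $r\geq R$, where $C$ and $R$ depend on $u$ only through a bound for $\sup|u|$.
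\end{lem}

\begin{proof}
Let $\varrho:=|x_0|$ be large and $\kappa:=\min\{\vartheta,1\}/4$. Rescale the cylinder $\{|t|<\kappa\varrho,\ |x-x_0|<\kappa\varrho\}\subset\E$ to unit size. The rescaled metric is within $C\varrho^{-\delta}$ of $g_0$ in $C^2$, and the rescaled function $\tilde u$ is $O(1/\varrho)$. By Theorem~\ref{bart}--(3), equation $\M(\tilde u)=0$ is uniformly elliptic on $B(0,1/2)$, and $\tilde u$ has an interior $C^{1,\alpha}$ bound \cite[Theorem 13.6]{GT}. The last term of \eqref{mc} is then $O(\varrho^{-\delta})$ in $C^{0,\alpha}$. Schauder estimates give $\|\tilde u\|_{C^2(B(0,1/4))}\leq C\varrho^{-\delta}$, and we scale back.
\end{proof}

\begin{lem}\label{comp}
Let $\Sigma$ and $\Sigma'$ be maximal Cauchy hypersurfaces, graphs of functions $u$ and $u'$ with finite limits $T$ and $T'$ at infinity. Then
\[
d(p,p')\leq\max\{T'-T,0\}\qquad\text{for all }p\in\Sigma,\ p'\in\Sigma'.
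\]
In particular, $u'\leq u$ if $T'\leq T$.
\end{lem}

\begin{proof}
Let $m_0:=\max\{T'-T,0\}$. Consider a future causal curve from a point $p\in\Sigma$ with $r(p)$ large. By \eqref{cone}, it stays in $\E$, at bounded coordinate distance from $p$, until $t$ reaches $\max\{T,T'\}+1$. From then on it is in $I^+(\Sigma')$. Since $g\to g_0$, it follows that
\[
\limsup_{p\to\infty}\ \max_{p'\in\Sigma'}d(p,p')\leq m_0.
\]
Assume that $m:=\sup_{\Sigma\times\Sigma'}d>m_0$. Then $m$ is finite, and there is a compact smooth domain $G\subset\Sigma$ such that $d(p,p')\leq(m+m_0)/2$ whenever $p$ is not in the interior of $G$. Let $\phi$ solve $\Delta_\Sigma\phi=1$ in $G$, $\phi=0$ on $\partial G$. As $\Sigma$ is maximal, its Jang operator satisfies
\[
\J(\eps\phi)=-\eps+O(\eps^2)<0\quad\text{on }G
\]
for small $\eps>0$. For small $\eps$, the maximum of $\eps\phi(p)+d(p,p')$ on $G\times\Sigma'$ is attained with $p$ in the interior of $G$ and $d(p,p')>0$. This contradicts Lemma~\ref{focus}--(2), applied with $\Sigma$ and $\Sigma'$ in place of $S$ and $\Sigma$.
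\end{proof}

We are now in a position to prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $T$ and consider the noncompact Cauchy hypersurface given by Lemma~\ref{gauge}--(1). By Theorem~\ref{dod}, Theorem~\ref{ext} applies to it, with empty boundary and $H=0$. We obtain a maximal hypersurface $\Sigma_T$, which is a Cauchy hypersurface by Lemma~\ref{cauchy}, and $u_T-T=O(r^{-\delta})$. Lemma~\ref{deriv} completes the proof of \eqref{decay}. By Lemma~\ref{comp}, $\Sigma_T$ is unique and $u_T$ is nondecreasing in $T$.

It remains to study the dependence on $T$. For $0<|\eps|\leq1$ let
\[
v_\eps:=\frac{u_{T+\eps}-u_T}{\eps}.
\]
By Lemma~\ref{comp}, the integral curves of $X$ between $\Sigma_T$ and $\Sigma_{T+\eps}$ have length at most $|\eps|$. Since $|g(X,X)|$ is bounded away from zero between $\Sigma_{T-1}$ and $\Sigma_{T+1}$, we get $0\leq v_\eps\leq C$ on $S$. In particular $u_{T+\eps}\to u_T$ as $\eps\to0$, and by Theorem~\ref{bart}--(2) the convergence is in $C^\infty_{\rm loc}$.

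Subtracting the two equations, we see that on each compact set $v_\eps$ solves, for small $\eps$, a linear elliptic equation whose coefficients converge smoothly to those of the linearization of $\M$ at $u_T$. For large $r$, by \eqref{mc} and Lemma~\ref{deriv}, this equation gives
\[
\big(\delta^{ij}+O(r^{-\delta})\big)\partial_{ij}v_\eps+O(r^{-1-\delta})\cdot\partial v_\eps=O(r^{-2-\delta}),
\]
uniformly in $\eps$. The operator on the left maps $r^{-\delta}$ to a function not larger than $-cr^{-2-\delta}$, with $c>0$, and $v_\eps\to1$ at infinity. By the maximum principle $|v_\eps-1|\leq Cr^{-\delta}$, with $C$ independent of $\eps$ and locally uniform in $T$.

By elliptic estimates, every sequence $\eps_k\to0$ has a subsequence along which $v_{\eps_k}$ converges in $C^\infty_{\rm loc}$ to some $v\geq0$. Let $\nu$ and $K$ now refer to $\Sigma_T$. The function $N:=-g(X,\nu)\,v$ solves
\[
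\Delta_{\Sigma_T}N=\big(|K|^2+\Ric(\nu,\nu)\big)N,\qquad\lim_{r\to\infty}N=1.
\]
By \eqref{tcc} and the maximum principle, this problem has at most one solution, and $0<N\leq1$. Hence $\partial_Tu_T=v$ exists and is positive. The same compactness and uniqueness argument, applied to $\partial_Tu_{T_k}$ with $T_k\to T$, shows that this derivative depends continuously on $T$. Therefore $(T,y)\mapsto(u_T(y),y)$ is a $C^1$ diffeomorphism of $\R\times S$ onto an open subset of $M$. The first component of its inverse is the required function, and its lapse is $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorem~\ref{dod}, the hypotheses on domains of dependence in Theorem~\ref{bart}--(1) and in Theorem~\ref{ext} are satisfied.
\end{proof}

\end{document}
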